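\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Hs}{\dot H^{s}}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Resolution near multi-solitons for gKdV]{Soliton resolution near multi-solitons for the supercritical generalized KdV equation in the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

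\begin{abstract}
We study the focusing generalized KdV equation with power $p>5$ in the scale-invariant Sobolev space. We prove that a solution which stays near a sum of $N$ separated solitons with distinct speeds, in the scale-invariant Lebesgue norm, is global and splits into $N$ solitons and a free Airy wave. The radiation may be large in the Sobolev norm, and the mass and energy may be infinite. The small perturbations that behave in this way form a manifold of codimension $N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine the long time behavior of solutions that remain near a sum of solitons for the focusing, mass-supercritical generalized KdV equation
\begin{equation}\label{gkdv}
u_t+(u_{xx}+f(u))_x=0,\qquad u(0)=u_0 .
\end{equation}
Here $u$ is real, $p>5$, and either $f(u)=|u|^{p-1}u$, or $p$ is an integer and $f(u)=u^p$. Set
\[
k=p-1,\qquad s=\frac12-\frac2k\in\Big(0,\frac12\Big),\qquad U(t)=e^{-t\pt_x^3}.
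\]
The symmetry $u\mapsto\lambda^{2/k}u(\lambda^3t,\lambda x)$ preserves the norms of the two spaces $\Hs\subset L^{k/2}$. The solitons of \eqref{gkdv} are $Q_c(x-ct)$, where
\[
Q_c(x)=\Big(\frac{(p+1)c}{2\cosh^2(k\sqrt c\,x/2)}\Big)^{1/k},\qquad Q_c''+f(Q_c)=cQ_c .
\]
For $c\in(0,\infty)^N$ and $y\in\R^N$ we write $\QQ(c,y)=\sum_jQ_{c_j}(\cdot-y_j)$.

The soliton resolution conjecture predicts that a bounded solution eventually consists of solitons and a free wave. For integer $p$, small solutions scatter in $\Hs$ by \cite{KPV93}. Large data scattering is known in $H^1$ for the defocusing equation \cite{FLPV}, and in part of the region below the ground state for the focusing one \cite{Sup}.

Much less is known when solitons are present. They are unstable for $p>5$ \cite{BSS,PW92}. The papers \cite{CMM,Co1,Co2} construct and classify the solutions that converge to solitons with no radiation at all. Jin, Lin and Zeng \cite{JLZ} constructed a center-stable manifold of the soliton in $H^1$ and proved orbital stability on it. By Martel and Merle \cite{MM}, a solution that stays $H^1$-close to a soliton converges to a soliton in a region $x>\beta t$, $\beta>0$; see \cite{MMT} for sums of subcritical solitons. These results leave open what becomes of the radiation, which lies to the left of that region. They also require finite mass and energy.

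Scattering of the radiation around one soliton was proved for $p=4$ by Tao \cite{Tao} and by Koch and Marzuola \cite{KM}, the latter in the critical space. For $p=5$, resolution near the ground state mass is treated in \cite{Crit}. For the cubic Schr\"odinger equation in three dimensions, Beceanu \cite{Be} constructed a center-stable manifold in the critical space. To our knowledge, scattering around solitons was not known for \eqref{gkdv} with $p>5$, even for one soliton and $H^1$ data.

Fix speeds $0<\sigma_1<\dots<\sigma_N$. Constants may depend on $p$ and $\sigma=(\sigma_j)$. Let $[0,T_+)$ be the forward lifespan of $u$, and call $y\in\R^N$ \emph{$\delta$-separated} if $y_{j+1}-y_j\ge1/\delta$ for all $j<N$.

\begin{definition}
A solution $u$ \emph{resolves into $N$ solitons} if $T_+=\infty$ and there are $c^+\in(0,\infty)^N$, $u_+\in\Hs$ and a $C^1$ path $x(t)\in\R^N$ with $x'(t)\to c^+$ such that
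\begin{equation}\label{res}
\lim_{t\to\infty}\n{u(t)-\QQ(c^+,x(t))-U(t)u_+}_{\Hs}=0 .
\end{equation}
\end{definition}

Our main theorem is the following.

\begin{theorem}\label{main}
For every $K>0$ there is $\delta>0$ with the following property. Suppose that $\n{u_0}_{\Hs}\le K$, that $\n{u_0-\QQ(\sigma,y)}_{L^{k/2}}\le\delta$ for some $\delta$-separated $y$, and that
\begin{equation}\label{close}
\sup_{0\le t<T_+}\ \inf_{\tilde y\in\R^N}\n{u(t)-\QQ(\sigma,\tilde y)}_{L^{k/2}}\le\delta .
\end{equation}
Then $u$ resolves into $N$ solitons. If $u_0\in H^1$, then $u_+\in H^1$ and \eqref{res} holds in $H^1$.
\end{theorem}

In particular, when the speeds are distinct, soliton resolution in $L^\infty$ already implies soliton resolution with scattering.

\begin{corollary}\label{weak}
Let $u$ be a solution that is bounded in $H^1$ on $[0,\infty)$. Suppose that $u(t)-\QQ(\sigma,y(t))\to0$ in $L^\infty$, where $y_{j+1}(t)-y_j(t)\to\infty$ for all $j<N$. Then $u(t)-\QQ(\sigma,y(t))-U(t)u_+\to0$ in $H^1$ for some $u_+\in H^1$.
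\end{corollary}

For small perturbations no assumption on the speeds is needed, and we can describe the set of admissible data.

\begin{definition}
Given a $\delta$-separated $y$, we say that $u$ is \emph{$\delta$-trapped} if
\[
\n{u_0-\QQ(\sigma,y)}_{\Hs}\le\delta\qquad\text{and}\qquad
\sup_{0\le t<T_+}\ \inf_{\tilde c,\tilde y}\n{u(t)-\QQ(\tilde c,\tilde y)}_{L^{k/2}}\le\delta ,
\]
where the infimum is over all $\tilde c\in(0,\infty)^N$ and $\tilde y\in\R^N$.
\end{definition}

\begin{theorem}\label{small}
There is $\delta_0>0$ such that for $\delta\le\delta_0$ every $\delta$-trapped solution resolves into $N$ solitons, with $|c^+-\sigma|+\n{u_+}_{\Hs}\ls\delta$. If $u_0\in H^1$, the convergence holds in $H^1$.
\end{theorem}

Thus a solution cannot blow up, or drift to another scale, while it stays near the soliton family in the critical norm. For $p=5$ this is false \cite{MMR}. With $N=1$, the theorem gives scattering of the radiation on the manifold of \cite{JLZ}. In the next statement $Y_j$ is the unstable eigenfunction at $Q_{\sigma_j}$, see Lemma \ref{spec}.

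\begin{theorem}\label{manifold}
There is $C_1$ such that the following holds for all small $\delta$. Let $y$ be $(\delta/C_1)$-separated and $\n{w}_{\Hs}\le\delta/C_1$. Then there is exactly one $a=a(w)\in\R^N$ for which the solution with data
\begin{equation}\label{data}
\QQ(\sigma,y)+w+\sum_ja_jY_j(\cdot-y_j)
\end{equation}
is $\delta$-trapped. The map $w\mapsto a(w)$ is continuous.
\end{theorem}

Letting $w$ range over a complement of the $N$ unstable directions, we obtain a topological manifold of codimension $N$. We make no claim about the solutions that leave the neighborhood of the solitons.

The main obstacle is at low frequency. A free wave in $\Hs$ need not be square integrable in time along the path of a soliton, although its derivative is. We therefore place each soliton on a slowly varying constant background $b_j(t)$. The speed then changes at first order in $b_j'$, which we can only bound in $L^2_t$, and we control it by an adiabatic invariant. Such invariants are known at a formal level from the theory of solitons on a mean flow \cite{MAFEH}. Since the radiation is unbounded, we define the modulation parameters by a stable ODE instead of orthogonality conditions.

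We use the exponentially weighted spaces of Pego and Weinstein \cite{PW94}, the linear Liouville theorem of Martel \cite{Ma}, and smoothing along the path of a soliton as in \cite{MM,Tao}. The splitting of the perturbation into an incoming part and a weighted part follows Mizumachi \cite{Mi}. Brouwer's theorem was used to handle the unstable modes in \cite{CMM}.

\section{Preliminaries}

\subsection{Notation and linear estimates}

Let $\Delta_hz=z(\cdot+h)-z$. For a spacetime norm $B$ put
\[
\n{z}_{B^s}^2=\int_0^\infty\n{\Delta_hz}_B^2\,\frac{dh}{h^{1+2s}} .
\]
The same formula with $B=L^2_x$ gives a multiple of the $\Hs$ norm.

Let $\nu=\sqrt{\sigma_1}/10$ and $\omega(y)=\operatorname{sech}(\nu y)$. We call $C^1$ curves $x_1(t),\dots,x_N(t)$ \emph{admissible} if $x_j'\ge\sigma_1/2$, and we set $\omega_j=\omega(x-x_j(t))$. On a given time interval define
\begin{gather*}
\n z_W=\n z_{L^5_xL^{10}_t}+\n z_{L^8_{t,x}},\qquad
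\n z_S=\n z_{L^{5k/4}_xL^{5k/2}_t}+\n z_{L^{2k}_{t,x}},\\
\n z_\Lambda=\sum_j\big(\n{\omega_jz}_{L^2_{t,x}}+\n{\omega_jz_x}_{L^2_{t,x}}\big),\qquad
\n z_X=\n z_{L^\infty_tL^2_x}+\n z_W+\n z_\Lambda,\\
\n z_Z=\n z_{L^\infty_t\Hs}+\n z_{W^s}+\sum_j\n{\omega_jz_x}_{L^2_{t,x}} .
\end{gather*}
Let $\n F_\cN$ be the infimum of $\n{G_0}_{L^1_xL^2_t}+\sum_j(\n{G_j}_{L^2_{t,x}}+\n{H_j}_{L^2_{t,x}})$ over all representations
\[
F=\pt_xG_0+\sum_j\big(\pt_x(\omega_jG_j)+\omega_jH_j\big).
\]
H\"older's inequality gives
\begin{equation}\label{holder}
\n{|z|^kw}_{L^1_xL^2_t}\le\n z_S^k\n w_W .
\end{equation}
We use the following estimates from \cite{KPV91,KPV93}:
\begin{equation}\label{kpv}
\n{U(t)g}_W\ls\n g_2,\qquad
\Big\|\pt_x^2\int_0^tU(t-t')G(t')\,dt'\Big\|_{L^\infty_xL^2_t}\ls\n G_{L^1_xL^2_t}.
\end{equation}

\begin{lemma}\label{airy}
Let the curves be admissible and $\gamma\ge0$. If $z_t+z_{xxx}+\gamma z=F$ on $[0,T]$, then $\n z_X\ls\n{z(0)}_2+\n F_\cN$, uniformly in $T$ and in the curves.
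\end{lemma}

\begin{proof}
For $\gamma>0$ the function $e^{-\gamma|t|}$ is an average of the functions $e^{i\lambda t}$, and multiplication by these preserves every norm above. So we may take $\gamma=0$.

Let $\psi=\sum_j(2+\tanh\nu(x-x_j(t)))$. Then $\psi_x=\nu\sum\omega_j^2$ and $\psi_t+\psi_{xxx}\le-\frac{\sigma_1}4\psi_x$. Moreover,
\[
\frac d{dt}\int\psi z^2=-3\int\psi_xz_x^2+\int(\psi_t+\psi_{xxx})z^2+2\int F\psi z .
\]
If $G_0=0$, the Cauchy--Schwarz inequality now bounds the $L^\infty_tL^2_x$ and $\Lambda$ norms. If $F=\pt_xG_0$ and $z(0)=0$, the same follows from \eqref{kpv}, since
\[
\Big|\iint G_0(\psi z)_x\Big|\ls\n{G_0}_{L^1_xL^2_t}\big(\n{z_x}_{L^\infty_xL^2_t}+\n{\psi_xz}_{L^2_tL^\infty_x}\big)
\ls\n{G_0}_{L^1_xL^2_t}\big(\n{G_0}_{L^1_xL^2_t}+\n z_\Lambda\big).
\]

In particular,
\begin{equation}\label{incr}
\Big\|\int_IU(-t)F(t)\,dt\Big\|_2\ls\n F_{\cN(I)}
\end{equation}
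for every interval $I$. By Minkowski's inequality, $\sum\n F_{\cN(I_n)}^2\ls\n F_\cN^2$ for disjoint intervals $I_n$. Hence $U(-t)z(t)$ has bounded $2$-variation in $L^2$. By the embedding $V^2\subset U^5$ for continuous paths \cite{HHK}, it suffices to bound atoms $\sum1_{I_n}U(t)g_n$ with $\sum\n{g_n}_2^5\le1$. These are bounded in $W$ by \eqref{kpv}, because all the exponents in $W$ are at least $5$.
\end{proof}

\subsection{Solutions in the critical space}

\begin{lemma}\label{crit}
We have
\begin{equation}\label{interp}
\n z_S\ls\n z_{L^\infty_tL^{k/2}_x}^{1-4/k}\n z_{W^s}^{4/k}.
\end{equation}
If $v_t+v_{xxx}=-f(z)_x$ and the curves are admissible, then
\begin{equation}\label{vZ}
\n v_Z\ls\n{v(0)}_{\Hs}+\n z_S^k\n z_{W^s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g(t,x)^2=\int_0^\infty|\Delta_hz|^2h^{-1-2s}dh$, so that $\n g_W\ls\n z_{W^s}$. Averaging $z=z(\cdot+h)-\Delta_hz$ over $0<h<\ell$ gives $|z|\ls\ell^{-2/k}\n{z(t)}_{k/2}+\ell^sg$. Optimizing in $\ell$ gives $|z|\ls\n{z(t)}_{k/2}^{1-4/k}g^{4/k}$, and \eqref{interp} follows.

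By \eqref{holder},
\begin{equation}\label{df}
\n{\Delta_hf(z)}_{L^1_xL^2_t}\ls\n z_S^k\n{\Delta_hz}_W .
\end{equation}
So Lemma \ref{airy} bounds $\n v_{X^s}$ by the right side of \eqref{vZ}. Finally, if $\phi\in C_c^\infty(1,2)$ has integral one, then $v_x=-\int(\phi(h)\Delta_hv_x+\phi'(h)\Delta_hv)\,dh$. Thus $\n{\omega_jv_x}_{L^2_{t,x}}\ls\n v_{\Lambda^s}$.
\end{proof}

A \emph{solution} is a function $u\in C_t\Hs$ that satisfies Duhamel's formula and has finite $W^s$ norm on compact time intervals. If $m$ is the sum of $|u|$, $|w|$ and their translates by $h$, then
\[
|\Delta_h(f(u)-f(w))|\ls m^k|\Delta_h(u-w)|+m^{k-1}\big(|u-w|+|u-w|(\cdot+h)\big)|\Delta_hw| .
\]
Together with Lemma \ref{crit}, this makes the Duhamel map a contraction on any interval on which $\n{U(t)u_0}_{W^s}$ is small in terms of $\n{u_0}_{\Hs}$. The usual local theory follows, as in \cite{KPV93}:
\begin{enumerate}
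\item There is a unique maximal solution, and it depends continuously on $u_0$ in $C_t\Hs\cap W^s$ on compact intervals.
\item If $T_+<\infty$, then $\n u_{S([0,T_+))}=\infty$.
\item If two initial data differ by an $L^2$ function, the difference of the solutions lies in $C_tL^2\cap W$ on compact intervals. This follows by applying \eqref{holder} to the Picard iterates.
\end{enumerate}

\subsection{Solitons on a background}

For $(c,b)$ near $(\sigma_j,0)$ there is an even solution $R=R_{c,b}$ of
\begin{equation}\label{Req}
R''+f(R+b)-f(b)=cR,\qquad R_{c,0}=Q_c .
\end{equation}
It is a $C^2$ function of $(c,b)$ with values in the space of functions whose derivatives of order $0$, $1$ and $2$ are $O(\omega^8)$. This follows from the implicit function theorem. Indeed, $f\in C^5$, and since $8\nu<\sqrt{\sigma_j}$ the operator
\[
L_j=-\pt_y^2+\sigma_j-V_j,\qquad V_j=f'(Q_{\sigma_j}),
\]
is invertible on even functions with this decay. We will also use that $\n{Q_c}_2^2=c^{-s}\n{Q_1}_2^2$ has nonzero derivative in $c$.

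\begin{lemma}\label{ident}
Suppose that $x\in\R^N$ is $\eta$-separated and $\n{\QQ(\tilde c,\tilde y)-\QQ(\sigma,x)}_{k/2}=\eta'\le\eta$, with $\eta$ small. Then, after relabeling, $|\tilde c-\sigma|+|\tilde y-x|\ls\eta'$.
\end{lemma}

\begin{proof}
Take a sequence with $\eta\to0$ and translate by $x_j$. Along a subsequence, each summand of $\QQ(\tilde c,\tilde y)$ converges in $L^{k/2}$ either strongly to a soliton or weakly to zero. For each $j$ at least one summand is of the first kind, and no summand is of the first kind for two values of $j$. So there is exactly one for each $j$, and it converges to $Q_{\sigma_j}$. The linear bound then follows from Taylor's formula, because $Q_c'$ and $\pt_cQ_c$ are linearly independent.
\end{proof}

\subsection{The linearized flow}

In this subsection $j$ is fixed and omitted, and $Q=Q_{\sigma}$. Let $H^m_\nu$ have the norm $\n{e^{\nu y}g}_{H^m}$, and let $E=L^\infty_tL^2_\nu\cap L^2_tH^1_\nu$. Suppose that $\ep_t+\ep_{yyy}-c(t)\ep_y=F$ with $c(t)\ge\sigma_1/2$ and $\ep(0)=0$. Then $w=e^{\nu y}\ep$ satisfies
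\[
\frac12\frac d{dt}\n w_2^2=-3\nu\n{w_y}_2^2-\nu(c-\nu^2)\n w_2^2+\ip{e^{\nu y}F,w},
\]
and therefore
\begin{equation}\label{wenergy}
\n\ep_E\ls\n F_{L^2_tH^{-1}_\nu}.
\end{equation}

Let $A=\pt_yL$, so that $AQ'=0$ and $A\pt_cQ=-Q'$. We use two published facts.
\begin{enumerate}
\item[(a)] For $p>5$, the operator $A$ on $L^2$ has exactly one eigenvalue $\mu$ with positive real part. It is real and algebraically simple \cite{PW92}.
\item[(b)] Let $w\in C(\R;H^1)\cap L^\infty(\R;H^1)$ solve $w_t=Aw$, and suppose that $\sup_t\n{w(t)}_{L^2(|y|>r)}\to0$ as $r\to\infty$. Then $w$ is a constant multiple of $Q'$ \cite{Ma}.
\end{enumerate}

\begin{lemma}\label{spec}
There are smooth functions $Y$ and $\eta_+\in L^2_{-\nu}$, decaying exponentially with their derivatives, such that
\[
AY=\mu Y,\quad A^*\eta_+=\mu\eta_+,\quad\ip{Y,\eta_+}=1,\quad\ip{Q',\eta_+}=\ip{\pt_cQ,\eta_+}=0 .
\]
The spectral projection of $A$ at $0$ in $L^2_\nu$ has the form $Pg=\ip{g,\eta_1}Q'+\ip{g,\eta_2}\pt_cQ$, with $\eta_1,\eta_2\in L^2_{-\nu}$.

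Let $\tilde A=A-P$, or $\tilde A=A-\gamma$ for a fixed $\gamma\in(0,\mu)$. If $\ep_t=\tilde A\ep+F$ on $[0,T]$ and $\ep(0)=0$, then, uniformly in $T$,
\begin{equation}\label{dich}
\n\ep_E\ls\n F_{L^2_tH^{-1}_\nu}+|\ip{\ep(T),\eta_+}| .
\end{equation}
\end{lemma}

\begin{proof}
Let $A_0=-\pt_y^3+\sigma\pt_y$. On $L^2_\nu$ the semigroup $e^{tA_0}$ decays exponentially and has the smoothing of the heat flow. By Duhamel's formula $e^{tA}-e^{tA_0}$ is compact, as in \cite{PW94}. So the spectrum of $A$ in $\operatorname{Re}\lambda\ge0$ consists of finitely many eigenvalues of finite multiplicity, and $e^{tA}$ decays exponentially on the complementary subspace.

We identify these eigenvalues. At $\pm\infty$ the equation $A\phi=\lambda\phi$ has exponents $r$ given by $\sigma r-r^3=\lambda$. If $-\nu\le\operatorname{Re}r<0$, then $\operatorname{Re}(\sigma r-r^3)<0$. By continuity from large real $\lambda$, for $\operatorname{Re}\lambda\ge0$ one exponent has real part less than $-\nu$ and the other two have nonnegative real part. An eigenfunction in $L^2_\nu$ therefore decays exponentially at $+\infty$, and at $-\infty$ it is governed by the other two exponents.

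If $\operatorname{Re}\lambda>0$, those two exponents have positive real part. So the generalized eigenspaces in $L^2_\nu$ and in $L^2$ coincide, and (a) applies. We take $\eta_+$ to be a multiple of $L(Y(-\cdot))$, which is an eigenfunction of $A^*$.

If $\lambda=i\tau\neq0$, then $\phi=Ce^{i\xi y}$ at $-\infty$ up to an exponentially small error, where $\xi^3+\sigma\xi=\tau$. The quantity $|L\phi|^2-2\tau\operatorname{Im}(\phi\bar\phi')$ is independent of $y$ and vanishes at $+\infty$. Its limit at $-\infty$ is $|C|^2(\xi^2+\sigma)(3\xi^2+\sigma)$, so $C=0$. Applying (b) to $\operatorname{Re}(e^{i\tau t}\phi)$ gives $\phi=0$.

If $\lambda=0$, the decaying solutions at $+\infty$ are the multiples of $Q'$. The Jordan chain ends with $\pt_cQ$, because the range of $A$ is orthogonal to $Q$ while $\ip{\pt_cQ,Q}\ne0$.

It follows that $e^{t\tilde A}$ grows exponentially on $Y$ and decays exponentially on $\eta_+^\perp$. Subtract from $\ep$ the solution of the equation with $A_0$ in place of $\tilde A$. By \eqref{wenergy}, this reduces \eqref{dich} to $F\in L^2_tL^2_\nu$. Integrating the $Y$ component backward from $T$ and the rest forward from $0$ bounds $\ep$ in $L^\infty_tL^2_\nu\cap L^2_tL^2_\nu$. A second use of \eqref{wenergy} gives the $L^2_tH^1_\nu$ bound.
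\end{proof}

\section{Decomposition of the solution near a sum of solitons}\label{sec:dec}

Let $\kappa>0$ be a small constant, depending only on $p$ and $\sigma$. For each $j$ choose $\chi_1,\chi_2,\chi_3\in C_c^\infty$ such that
\begin{equation}\label{chi}
\n{\chi_1-\eta_1}_{L^2_{-\nu}}+\n{\chi_2-\eta_2}_{L^2_{-\nu}}+\n{\chi_3}_{L^2_{-\nu}}\le\kappa,\qquad
\int\chi_1=\int\chi_2=0,\quad\int\chi_3=1 .
\end{equation}
This is possible because a bump placed far to the right has small norm in $L^2_{-\nu}$. In formulas concerning the $j$th soliton, the functions $\chi_i$, $\eta_i$, $\eta_+$, $V_j$ and $Q=Q_{\sigma_j}$ are evaluated at $x-x_j(t)$. Constants denoted by $C_0$ are independent of $\kappa$; all others may depend on it.

Let $u$ be a solution and let $y$ be $\delta$-separated. Put
\[
R_j=R_{c_j(t),b_j(t)}(x-x_j(t)),\qquad z=u-\sum_jR_j,\qquad\zeta_j=u-R_j-b_j ,
\]
where the parameters solve the locally Lipschitz system
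\begin{equation}\label{ode}
x_j'=c_j-\ip{\zeta_j,\chi_1},\qquad c_j'=\ip{\zeta_j,\chi_2},\qquad b_j'=\ip{\zeta_j,\chi_3},
\end{equation}
with initial values $(y_j,\sigma_j,0)$. Thus $z(0)=z_0:=u_0-\QQ(\sigma,y)$. With all norms taken on $[0,T]$, define
\begin{gather*}
\cA=\delta+\n z_{L^\infty_tL^{k/2}_x}+\sum_j\big(\n{b_j}_\infty+\n{c_j-\sigma_j}_\infty\big),\qquad\theta=\cA+\n z_S,\\
n_j=\n{\omega_j\zeta_j}_{L^2_{t,x}}+\n{b_j}_\infty,\qquad\cB=\n z_Z+\sum_jn_j .
\end{gather*}
The function $\theta(T)$ is continuous and nondecreasing. The unstable coordinates $\alpha=(\alpha_j)$ are
\[
\alpha_j(t)=\ip{u(t)-Q,\eta_+}.
\]
In Sections \ref{sec:dec}--\ref{sec:speed} we assume that
\begin{equation}\label{boot}
T<T_+,\qquad\theta(T)\le\rho ,
\end{equation}
where $\rho$ is a small constant, chosen after $\kappa$. We do not assume that $\cB$ is small.

Let $\tau_j=\sum_{i\ne j}\omega_i$. As long as the gaps $x_{j+1}-x_j$ exceed $1/(2\delta)$, we have
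\begin{equation}\label{par}
|x_j'-c_j|+|c_j'|+|b_j'|\ls\n{\omega_j\zeta_j(t)}_2\ls\cA .
\end{equation}
So the gaps grow at least linearly, \eqref{par} holds on $[0,T]$, and the curves are admissible. In particular $\cB<\infty$, by \eqref{vZ} applied to $u$. Also
\begin{equation}\label{tail}
\n{\omega_j\tau_j}_{L^\infty_tL^2_x}+\n{\tau_j}_{L^r(\omega_j^2dxdt)}\ls\delta^2\qquad(1\le r\le2k).
\end{equation}
Since $b_j'+b_j=\ip{z+\sum_{i\ne j}R_i,\chi_3}$, we have $\n{b_j}_{L^{2k}_t}\ls\theta$. Hence
\begin{equation}\label{zeta}
\n{\zeta_j}_{L^{2k}(\omega_j^2dxdt)}\ls\theta .
\end{equation}

\begin{lemma}\label{test}
Let $\chi$ be a fixed smooth function of $x-x_j(t)$ that decays exponentially with its derivatives, and let $q=u-Q$. Then
\[
\frac d{dt}\ip{q,\chi}=\ip{q,A^*\chi}+(x_j'-\sigma_j)\ip{Q',\chi}+e(t),\qquad\int_I|e|\,dt\ls\theta\cA\quad\text{if }|I|\le1 .
\]
In particular, $\alpha_j'=\mu_j\alpha_j+e(t)$ with $e$ of this size.
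\end{lemma}

\begin{proof}
In the moving frame,
\[
q_t=Aq+(x_j'-\sigma_j)(Q'+q_y)-\pt_y\big(f(Q+q)-f(Q)-V_jq\big).
\]
The last bracket is $O(q^2+|q|^p)=O(z^2+|z|^p+\cA^2+\tau_j)$. Use \eqref{par}, the inequality $k/2>2$, and
\[
\int|\chi'||z|^p\,dx\ls\n z_{2k}^k\n z_{k/2}.\qedhere
\]
\end{proof}

We now split $z$. Let $\Psi(r,w)=f(r+w)-f(w)$ and
\[
w_j=z+\sum_{i<j}R_i,\qquad\Gamma_j=\Psi(R_j,w_j)-\Psi(R_j,b_j).
\]
Since $f(u)-f(z)=\sum_j\Psi(R_j,w_j)$, equation \eqref{Req} gives
\begin{gather}
z_t+z_{xxx}=-f(z)_x+\sum_jF_j,\label{zeq}\\
F_j=-\pt_x\Gamma_j+(x_j'-c_j)\pt_xR_j-c_j'\pt_cR_j-b_j'\pt_bR_j .\nonumber
\end{gather}
Accordingly $z=v+\sum_j\ep_j$, where
\[
(\pt_t+\pt_x^3)v=-f(z)_x,\quad v(0)=z_0,\qquad(\pt_t+\pt_x^3)\ep_j=F_j,\quad\ep_j(0)=0 .
\]
Weighted norms of $\ep_j$ and $F_j$ are taken in the variable $x-x_j(t)$. For a time interval $I$ let
\begin{gather*}
M_j(I)=\n{\omega_j(|\zeta_j|+|\zeta_j|^k+\tau_j)}_{L^2(I\times\R)},\\
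M(I)=\n z_{S(I)}^k+\sum_j\big(M_j(I)+\n{\omega_jz_x}_{L^2(I\times\R)}\big).
\end{gather*}
By \eqref{tail} and \eqref{zeta},
\begin{equation}\label{Mj}
M_j([0,T])\ls n_j+\theta^2 .
\end{equation}

\begin{lemma}\label{source}
On any interval $I\subset[0,T]$, and for $0<h\le1$,
\begin{gather}
\n{F_j}_\cN+\n{F_j}_{L^2_tH^{-1}_\nu}\ls M_j(I),\label{F1}\\
\n{\Delta_hF_j}_\cN\ls\n z_S^k\n{\Delta_hz}_W+hM(I).\label{F2}
\end{gather}
On $[0,T]$,
\begin{equation}\label{F3}
\n{\Gamma_j-V_j\zeta_j}_{L^2_tL^2_\nu}\ls\theta(\theta+n_j).
\end{equation}
\end{lemma}

\begin{proof}
For bounded $r$ we have
\[
|\pt_w\Psi|\ls|r|(1+|w|^{k-1}),\quad|\pt_w^2\Psi|\ls|r|(1+|w|^{k-2}),\quad|\pt_r\pt_w\Psi|\ls1+|w|^{k-1}.
\]
Also $w_j-b_j=\zeta_j+O(\tau_j)$. Hence $|\Gamma_j|\ls\omega_j^8(|\zeta_j|+|\zeta_j|^k+\tau_j)$, which with \eqref{par} gives \eqref{F1}.

Translating first $w_j$ and then $R_j$, we find
\[
|\Delta_h\Gamma_j|\ls\omega_j^8(|\Delta_hz|+h\tau_j)\big(1+|z|^k+|z(\cdot+h)|^k\big)+h\omega_j^8(|\zeta_j|+|\zeta_j|^k+\tau_j).
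\]
The products of $|\Delta_hz|$ with the $k$th powers are estimated by \eqref{holder}. The other terms are localized sources in $L^2_{t,x}$, and $\n{\omega_j\Delta_hz}_2\ls h\n{\omega_jz_x}_2$. This proves \eqref{F2}.

Finally, $\pt_w\Psi(R_j,b_j)=V_j+O(\theta\omega_j^8)$, so
\[
|\Gamma_j-V_j\zeta_j|\ls\omega_j^8(\theta|\zeta_j|+\zeta_j^2+|\zeta_j|^k+\tau_j).
\]
Since $\zeta_j^2\le\theta|\zeta_j|+\theta^{2-k}|\zeta_j|^k$, estimates \eqref{tail} and \eqref{zeta} give \eqref{F3}.
\end{proof}

\section{Spacetime estimates for the radiation}

The next estimate is the core of the paper. Its constant does not depend on $T$ or on the size of $z_0$.

\begin{proposition}\label{key}
Under \eqref{boot}, $\ \cB\ls\n{z_0}_{\Hs}+|\alpha(T)|+\theta^2$.
\end{proposition}

\begin{proof}
Let
\[
D=\n{z_0}_{\Hs}+|\alpha(T)|+\theta(\theta+\cB),\qquad D_j=D+\sum_{i>j}n_i .
\]
It suffices to prove $\cB\ls D$. By \eqref{vZ}, Lemma \ref{airy}, \eqref{wenergy}, \eqref{Mj} and \eqref{F1},
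\begin{equation}\label{crude}
\n v_Z\ls D,\qquad\n{\ep_i}_X+\n{\ep_i}_E\ls n_i+\theta^2 .
\end{equation}
In Steps 1--3 we fix $j$ and prove that $n_j\ls D_j$.

\smallskip
\textbf{Step 1.} (The incoming wave) Let $\bar v=\ip{v,\chi_3}$ and $\beta=b_j-\bar v$. Then
\begin{equation}\label{split}
\zeta_j=\ep_j-\beta+g,\qquad g=(v-\bar v)+\sum_{i\ne j}(\ep_i+R_i).
\end{equation}
The Poincar\'e inequality for the exponential weight gives $\n{\omega_j(v-\bar v)}_2\ls\n{\omega_jv_x}_2$. For $i>j$ we use $\n{\ep_i}_X\ls D_j$. For $i<j$ we use
\begin{equation}\label{slow}
\omega_j\le2e^{\nu(x-x_j)}\le2e^{-\nu/\delta}e^{\nu(x-x_i)},
\end{equation}
which gains a factor $\delta\le\theta$ in front of $\n{\ep_i}_E$. With \eqref{tail}, this shows that
\begin{equation}\label{g}
\n{\omega_jg}_{L^2_{t,x}}\ls D_j .
\end{equation}

\textbf{Step 2.} (The background) We have $\n{\bar v}_\infty\ls D$ and
\[
\bar v'=\ip{v_x,x_j'\chi_3-\chi_3''}+\ip{f(z),\chi_3'} .
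\]
The last term is $O(\n z_{2k}^k\n z_{k/2})$, so $\n{\bar v'}_{L^2_t}\ls D$. By \eqref{ode} and \eqref{split},
\[
b_j'=-\beta+\ip{\ep_j+g,\chi_3},\qquad\beta'+\beta=\ip{\ep_j+g,\chi_3}-\bar v',\qquad|\beta(0)|\ls D .
\]
Therefore, by \eqref{chi} and \eqref{g},
\begin{equation}\label{beta}
\n\beta_{L^2_t}+\n{b_j'}_{L^2_t}+\n{b_j}_\infty\le C_0\kappa\n{\ep_j}_E+CD_j .
\end{equation}

\textbf{Step 3.} (The emitted wave) In the moving frame, $\pt_t\ep_j=(A-P)\ep_j+\tilde F$, where
\begin{align*}
\tilde F={}&(x_j'-\sigma_j)\pt_y\ep_j-\pt_y(\Gamma_j-V_j\zeta_j)-\pt_y(V_j(g-\beta))-b_j'\pt_bR_j\\
&+\big[P\ep_j-\ip{\zeta_j,\chi_1}\pt_yR_j-\ip{\zeta_j,\chi_2}\pt_cR_j\big].
\end{align*}
In $L^2_tH^{-1}_\nu$ the first two terms are $O(D)$, by \eqref{par}, \eqref{crude} and \eqref{F3}. The next two are controlled by \eqref{g} and \eqref{beta}. Since $\chi_1$ and $\chi_2$ have mean zero, the bracket equals
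\[
\big(\ip{\ep_j,\eta_1-\chi_1}-\ip{g,\chi_1}\big)Q'+\big(\ip{\ep_j,\eta_2-\chi_2}-\ip{g,\chi_2}\big)\pt_cQ+O(\theta\n{\omega_j\zeta_j(t)}_2\,\omega_j^8).
\]
Thus $\n{\tilde F}_{L^2_tH^{-1}_\nu}\le C_0\kappa\n{\ep_j}_E+CD_j$.

At time $T$,
\[
\ip{\ep_j,\eta_+}=\alpha_j-\ip{R_j-Q,\eta_+}-\ip{v,\eta_+}-\sum_{i\ne j}\ip{\ep_i+R_i,\eta_+}.
\]
As $\eta_+\perp\pt_cQ$, the second term is at most $C_0|b_j|+C\theta^2$ in size. The others are $O(D_j)$; for $i<j$ use $\eta_+\in L^2_{-\nu}$ and \eqref{slow}. Now \eqref{beta} and \eqref{dich} give
\[
\n{\ep_j}_E\le C_0\kappa\n{\ep_j}_E+CD_j .
\]
For small $\kappa$ this yields $\n{\ep_j}_E\ls D_j$. Then $n_j\ls D_j$, by \eqref{split}, \eqref{g} and \eqref{beta}.

\smallskip
\textbf{Step 4.} (Conclusion) Downward induction from $j=N$ gives $n_j\ls D$ for all $j$. By \eqref{crude}, $\n{\ep_j}_X\ls D$, and hence $\sum\n{\omega_jz_x}_{L^2_{t,x}}+M([0,T])\ls D$. Using \eqref{F2} and Lemma \ref{airy} for $h\le1$, and the triangle inequality for $h>1$, we get
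\[
\n{\Delta_h\ep_j}_{L^\infty_tL^2_x}+\n{\Delta_h\ep_j}_W\ls\theta^k\n{\Delta_hz}_W+\min(h,1)D .
\]
Square and integrate against $h^{-1-2s}dh$. Since $0<s<1$, we obtain $\n z_Z\ls D$.
\end{proof}

\section{Control of the speeds}\label{sec:speed}

Proposition \ref{key} bounds $c_j'$ only in $L^2_t$. To control $c_j$ itself we construct an adiabatic invariant. Let
\[
m=\frac12\int R_{c,b}^2,\qquad m_1=\int R_{c,b}.
\]
Since $\pt_cm\ne0$, we can use $(m,b)$ as coordinates near $c=\sigma_j$, $b=0$, and write $m_1=m_1(m,b)$. By the method of characteristics there is a $C^1$ function $\cJ$ with
\[
\pt_b\cJ=m_1\pt_m\cJ,\qquad\cJ(m,0)=m .
\]

\begin{lemma}\label{adiab}
Let $\tilde m=m(c_j,b_j)+\ip{\zeta_j,R_j}$. Under \eqref{boot},
\[
\int_0^T\Big|\frac d{dt}\cJ(\tilde m,b_j)\Big|\,dt\ls\cB^2+\theta^2,\qquad
\n{c_j-\sigma_j}_\infty\ls\cB+\cB^2+\theta^2 .
\]
\end{lemma}

\begin{proof}
We omit $j$. By \eqref{Req},
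\[
u_{xx}+f(u)=cR+f(b)+\zeta_{xx}+f'(R+b)\zeta+O(\zeta^2+|\zeta|^p),
\]
and $R_{xxx}+f'(R+b)R_x=cR_x$. Let $e(t)$ denote any quantity bounded by $C\int\omega_j^2(\zeta^2+|\zeta|^p)\,dx$. Then, using \eqref{par} for the second identity,
\[
\ip{u_t,R}=c\ip{\zeta,R_x}+e,\qquad\ip{u-R,R_t}=b\,\frac{dm_1}{dt}-c\ip{\zeta,R_x}+e .
\]
The sum of the left sides is the derivative of $\int(uR-R^2/2)=\tilde m+bm_1$. Hence $\tilde m'+m_1(m,b)b'=e$. Since $|\tilde m-m|\,|b'|\ls\n{\omega_j\zeta}_2^2$,
\[
\frac d{dt}\cJ(\tilde m,b)=\pt_m\cJ\cdot\big(\tilde m'+m_1(\tilde m,b)b'\big)=e .
\]
As $2<p<2k$, estimate \eqref{zeta} gives the first claim. The second follows because
\[
|\cJ(\tilde m,b)-m(c,0)|\ls|b|+\n{\omega_j\zeta(t)}_2\ls\cB+\theta^2 .\qedhere
\]
\end{proof}

\begin{corollary}\label{smallcor}
If \eqref{boot} holds and $\n{z_0}_{\Hs}\le\rho$, then $\theta+\cB\ls\delta+\n{z_0}_{\Hs}+|\alpha(T)|$.
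\end{corollary}

\begin{proof}
Since $|\alpha(T)|\ls\theta$, Proposition \ref{key} gives $\cB\ls1$. By \eqref{interp} and Lemma \ref{adiab}, $\theta\ls\delta+\cB+\theta^2$. Apply Proposition \ref{key} again and absorb $\theta^2$.
\end{proof}

For large radiation we show instead that the solution of \eqref{ode} follows the solitons in \eqref{close}.

\begin{lemma}\label{track}
If \eqref{boot} and \eqref{close} hold and $\n{z_0}_{k/2}\le\delta$, then $\cA\ls\delta$.
\end{lemma}

\begin{proof}
For each $t$ choose $\tilde y$ with $\n{u-\QQ(\sigma,\tilde y)}_{k/2}\le2\delta$. By Lemma \ref{ident}, $|\tilde y-x(t)|\ls\cA$. Fix $j$, and let
\[
q=u-Q,\qquad\xi=\ip{q,Q'}/\n{Q'}_2^2,\qquad\hat c=c_j-\sigma_j .
\]
When paired with a fixed exponentially decaying function, and up to errors $O(\delta+\cA^2)$,
\[
q=(x_j-\tilde y_j)Q'=\xi Q',\qquad\zeta_j=\xi Q'-\hat c\,\pt_cQ-b_j(1+\pt_bR_{\sigma_j,0}).
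\]
Since $AQ'=0$, Lemma \ref{test} gives $\xi'=x_j'-\sigma_j+e$, where $\int_I|e|\ls\delta+\theta\cA$ for $|I|\le1$. By \eqref{ode} and \eqref{chi}, the vector $\Xi=(\xi,\hat c,b_j)$ satisfies
\[
\Xi'=\left[\begin{pmatrix}-1&1&*\\0&-1&*\\0&0&-1\end{pmatrix}+\mathcal E\right]\Xi+e ,
\]
with a vector $e$ of the same size. Here the entries $*$ are constants independent of $\kappa$, and $\mathcal E$ is a constant matrix with $|\mathcal E|\le C_0\kappa$. For small $\kappa$ all eigenvalues have negative real part. Since $|\Xi(0)|\ls\delta$, we get $|\Xi|\ls\delta+\theta\cA$ on $[0,T]$. Finally,
\[
\n{z(t)}_{k/2}\ls\delta+|\tilde y-x(t)|+\sum_j(|c_j-\sigma_j|+|b_j|)\ls\delta+\theta\cA .
\]
Thus $\cA\ls\delta+\theta\cA$, and the lemma follows.
\end{proof}

\section{Convergence to solitons and a free wave - Proof of Theorems \ref{main} and \ref{small}}

\begin{proposition}\label{conv}
Suppose that $\theta(T)\le\rho$ for every $T$ for which the decomposition is defined. Then $u$ resolves into $N$ solitons. If $u_0\in H^1$, the convergence holds in $H^1$.
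\end{proposition}

\begin{proof}
The solution of \eqref{ode} exists on $[0,T_+)$, and $\n u_S$ is finite on bounded subintervals. So $T_+=\infty$. By Proposition \ref{key}, $\cB$ is finite on $[0,\infty)$. Hence $M([t,\infty))\to0$ as $t\to\infty$.

Apply \eqref{incr} to \eqref{zeq}, using \eqref{df}, \eqref{F1} and \eqref{F2}. For $t'>t$ and $I=[t,\infty)$,
\begin{equation}\label{cauchy}
\n{\Delta_h(U(-t')z(t')-U(-t)z(t))}_2\ls\n z_{S(I)}^k\n{\Delta_hz}_W+\min(h,1)M(I).
\end{equation}
So $U(-t)z(t)$ converges in $\Hs$ to some $u_+$.

By dispersion and density, $z(t)\to0$ in $L^{k/2}$. The equation $b_j'+b_j=\ip{z+\sum_{i\ne j}R_i,\chi_3}$ then gives $b_j\to0$, and so $\n{\omega_j\zeta_j(t)}_2\to0$. By Lemma \ref{adiab}, $\cJ(\tilde m,b_j)$ has a limit. Therefore $c_j(t)$ has a limit $c_j^+$, and $x_j'\to c_j^+$ by \eqref{par}. Since $R_j-Q_{c_j^+}(\cdot-x_j)\to0$ in $H^1$, this proves \eqref{res}.

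If $u_0\in H^1$, then $z\in W$ on compact intervals. Lemma \ref{airy} gives
\[
\n z_W\ls\n{z_0}_2+\theta^k\n z_W+M,\qquad
\n{\Delta_hz}_W\ls h\n{z_0'}_2+\theta^k\n{\Delta_hz}_W+hM\quad(h\le1),
\]
where $M=M([0,\infty))$. So $\n z_W$ and $\sup_{h\le1}h^{-1}\n{\Delta_hz}_W$ are finite on $[0,\infty)$. Now \eqref{incr}, \eqref{holder} and \eqref{F1} give convergence of $U(-t)z(t)$ in $L^2$. Dividing \eqref{cauchy} by $h$ and letting $h\to0$ gives convergence in $\dot H^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\theta(0)\ls\delta$. As long as $\theta(T)\le\rho$, Proposition \ref{key} gives $\cB\ls1+K$ and Lemma \ref{track} gives $\cA\ls\delta$. By \eqref{interp},
\[
\theta\ls\delta+\delta^{1-4/k}(1+K)^{4/k}.
\]
If $\delta$ is small in terms of $K$, this gives $\theta\le\rho/2$. By continuity, Proposition \ref{conv} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weak}]
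The difference $u(t)-\QQ(\sigma,y(t))$ is bounded in $L^2$, so it tends to zero in $L^{k/2}$. Apply Theorem \ref{main} from a large initial time. Free waves tend to zero in $L^{k/2}$, so Lemma \ref{ident} shows that $c^+=\sigma$ and $x(t)-y(t)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Suppose $\theta(T)\le\rho$, and choose $\tilde c,\tilde y$ with $\n{u(T)-\QQ(\tilde c,\tilde y)}_{k/2}\le2\delta$. By Lemma \ref{ident}, after relabeling, $|\tilde c-\sigma|+|\tilde y-x(T)|\ls\theta$. Since $\eta_+$ is orthogonal to $Q'$ and $\pt_cQ$, Taylor's formula gives $|\alpha(T)|\ls\delta+\theta^2$. Corollary \ref{smallcor} then yields
\begin{equation}\label{trapbound}
\theta+\cB\ls\delta .
\end{equation}
By continuity \eqref{trapbound} holds for all $T$, and Proposition \ref{conv} applies.
\end{proof}

\section{The center-stable manifold - Proof of Theorem \ref{manifold}}

\textbf{Step 1.} (Existence) Let $\delta'=\delta/C_1$, and use the decomposition with $\delta'$ in place of $\delta$ for the solution with data \eqref{data}. Fix a small $\rho'\ll\rho$ and let
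\[
\mathcal O=\{(a,T):\ |a|<\rho',\ 0\le T<T_+,\ \theta(T)<\rho\}.
\]
By continuous dependence, $\mathcal O$ is open in $\R^N\times[0,\infty)$, and $\alpha(T)$ is continuous on it. At $T=0$ the map $a\mapsto\alpha(0)$ is affine and equals $a+O(\delta')$ on $|a|<\rho'$, so it has degree one at $0$.

Suppose $(a,T)\in\mathcal O$ and $\alpha(T)=0$. Corollary \ref{smallcor} gives $\theta\ls\delta'+|a|$. Integrating $\alpha_j'=\mu_j\alpha_j+e$ backward from $T$ gives $|\alpha(0)|\ls\theta^2$, by Lemma \ref{test}. Hence $|a|\ls\delta'+|a|^2$, so
\begin{equation}\label{zeros}
|a|+\theta(T)\ls\delta' .
\end{equation}
This bound passes to limits by continuous dependence and the blow-up criterion. Therefore the zeros of $\alpha$ with bounded $T$ form a compact subset of $\mathcal O$.

By homotopy invariance of the degree, for every $T$ there is $a_T$ such that $(a_T,T)\in\mathcal O$ and $\alpha(T)=0$. Any limit point $a$ of $a_T$ as $T\to\infty$ satisfies \eqref{zeros} for all times. If $C_1$ is large, the corresponding solution is $\delta$-trapped.

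\smallskip
\textbf{Step 2.} (The difference of two trapped solutions) Let $u$ and $\hat u$ be $\delta$-trapped solutions corresponding to the same $w$ and to $a$ and $\hat a$. Both satisfy \eqref{trapbound}. Put $\ell(t)=\max_j|\hat x_j(t)-x_j(t)|$, so that $\ell(0)=0$. Suppose that $\ell\le\ell_0$ on $[0,T]$, where $\ell_0$ is a small constant, and let $\eta=\ell_0+\sqrt\delta$. All weights and frames below are those of $u$.

Let $\gamma=\frac12\min\mu_j$ and $d=e^{-\gamma t}(\hat u-u)$. Then
\[
d_t+d_{xxx}+\gamma d=-\sum_j(V_jd)_x-(\mathcal Vd)_x,\qquad
\mathcal V=\int_0^1f'(u+\lambda(\hat u-u))\,d\lambda-\sum_jV_j .
\]
The quantity $\cD=\n d_X$ is finite by the local theory. Since $|z|\le\sqrt\delta+\delta^{(1-k)/2}|z|^k$,
\[
|\mathcal V|\ls\eta\sum_j\omega_j^2+\delta^{(1-k)/2}(|z|^k+|\hat z|^k).
\]
Hence $\n{(\mathcal Vd)_x}_\cN\ls\eta\cD$, by \eqref{holder} and \eqref{trapbound}.

Write $d=d_0+\sum_jd_j$, where each term solves the damped Airy equation. The term $d_0$ has data $d(0)$ and source $-(\mathcal Vd)_x$. The term $d_j$ has zero data and source $-(V_jd)_x$. With $\tilde n_j=\n{\omega_jd}_{L^2_{t,x}}$, Lemma \ref{airy} and the argument for \eqref{wenergy} give
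\[
\n{d_0}_X\ls\n{d(0)}_2+\eta\cD,\qquad\n{d_j}_X+\n{d_j}_E\ls\tilde n_j .
\]
In the $j$th frame,
\[
\pt_td_j=(A-\gamma)d_j+(x_j'-\sigma_j)\pt_yd_j-\pt_y\big(V_j(d-d_j)\big).
\]
Let $\tilde\alpha_j=\ip{d,\eta_+}$. Apply \eqref{dich}, using \eqref{slow} for the terms $d_i$ with $1\le i<j$, as in Proposition \ref{key}. We obtain
\[
\tilde n_j\ls\n{d(0)}_2+|\tilde\alpha(T)|+\eta\cD+\sum_{i>j}\tilde n_i .
\]
By downward induction, $\cD\ls\n{d(0)}_2+|\tilde\alpha(T)|+\eta\cD$.

Pairing the equation for $d$ with $\eta_+$ gives $\tilde\alpha_j'=(\mu_j-\gamma)\tilde\alpha_j+e$, where $\int_I|e|\ls\eta\cD$ for $|I|\le1$. Integrating backward,
\[
\n{d(0)}_2\ls|\hat a-a|\ls|\tilde\alpha(0)|\ls|\tilde\alpha(T)|+\eta\cD .
\]
For small $\eta$ we conclude that $\cD+|\hat a-a|\ls|\tilde\alpha(T)|$. In other words,
\begin{equation}\label{cone}
\n{\hat u(T)-u(T)}_2+e^{\gamma T}|\hat a-a|\ls\max_j|\ip{\hat u(T)-u(T),\eta_+}| .
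\end{equation}

\textbf{Step 3.} (Uniqueness and continuity) By \eqref{trapbound},
\[
\hat u(T)-u(T)=\QQ(\sigma,\hat x(T))-\QQ(\sigma,x(T))+O(\delta)\qquad\text{in }L^{k/2}.
\]
Since $\eta_+\perp Q'$, the right side of \eqref{cone} is $O(\delta+\ell(T)^2)$. Pairing with $Q'$ in each frame gives
\[
\ell(T)\ls\delta+\n{\hat u(T)-u(T)}_2\ls\delta+\ell(T)^2 .
\]
By continuity $\ell(T)\ls\delta$ for all $T$. So \eqref{cone} holds for all $T$ with a bounded right side, and $\hat a=a$.

Finally, let $w_n\to w$. By Step 1 and continuous dependence, every limit point of $a(w_n)$ satisfies \eqref{zeros} for all times. By uniqueness it equals $a(w)$. This completes the proof of Theorem \ref{manifold}. \qed

\end{document}
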